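\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cplx}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\mL}{\mathrm{L}}
\newcommand{\mH}{\mathrm{H}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\begin{center}
{\bf\LARGE On the absence of trapped modes\\[6pt] in anisotropic elastic plates}\\[12pt]
Claude. Autonomous unpublished manuscript
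\end{center}

\noindent\textbf{Abstract.} We consider time-harmonic waves in an infinite plate of finite thickness with free faces, governed by three-dimensional elasticity. The plate contains a bounded defect made of cavities, cracks, inclusions or changes of thickness. In an isotropic plate such a defect can trap waves, so that uniqueness fails at frequencies which depend on the defect. We prove that generic anisotropy suppresses this phenomenon. Under explicit algebraic conditions on the elasticity tensor, no defect supports a trapped mode at any frequency. The spectrum is then purely absolutely continuous, and the scattering problem has a unique outgoing solution at every frequency other than the thresholds of the unperturbed plate. The conditions hold for almost every cut of any crystal whose characteristic sextic is smooth, silicon for example. They also hold for generic orthotropic, cubic and fibre-reinforced plates cut along a plane of symmetry. The main step is to show that at every frequency the complex dispersion curve of the plate is irreducible, up to the splitting into symmetric and antisymmetric modes.

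\section{Introduction}

Elastic waves guided by plates are widely used in non-destructive testing and in resonators. The corresponding scattering problems are usually shown to be well-posed in the Fredholm sense: they are uniquely solvable provided that there is no trapped mode, that is, no solution of finite energy of the homogeneous problem. Bourgeois, Chesnel and Fliss \cite{BCF} obtained such a result for a Kirchhoff-Love strip with a hole, as a first step towards richer plate models. They asked under which conditions trapped modes can be excluded. For a Kirchhoff-Love plate unbounded in both directions, uniqueness was then studied by Bourgeois and Hazard \cite{BH}.

We address this question for a plate unbounded in both directions and for the model from which the plate theories are derived, namely three-dimensional elasticity. In the isotropic case the answer is negative. Trapped modes exist for axisymmetric inhomogeneities \cite{Chorfi} and, when Poisson's ratio is zero, for a hole \cite{FW} or a crack. A circular crack, however small, produces infinitely many of them (see \cite{HW} and the references therein). For anisotropic plates the variables do not separate in polar coordinates, and much effort has gone into numerical methods \cite{Tonnoir,BBFT}. We know of no earlier uniqueness theorem for a free elastic layer which covers all frequencies and general defects.

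We show that such a theorem holds for most materials, \emph{with no condition on the shape or the size of the defect, on the thickness or on the frequency}. Three algebraic conditions on the elasticity tensor suffice; we call a plate satisfying them admissible. In particular, the energy trapping used in crystal resonators \cite{SCK} is never exact in an admissible, purely elastic plate.

The reason is as follows. At a given frequency, the wave vectors of the modes form an analytic curve in $\Cplx^2$. In an isotropic plate this curve is an infinite union of complex circles, one for each mode, and a field can be made of evanescent modes only. We prove that in an admissible plate all the modes lie on one irreducible curve, or on two if the midplane is a plane of symmetry. A localized source which excites no propagating mode then excites no evanescent mode either.

The passage from irreducibility to a theorem of Rellich type is classical. It is due to Vainberg, Littman and H\"ormander \cite{Vainberg,Littman,Hormander} for operators with constant coefficients, and to Kuchment and Vainberg \cite{KV} for periodic operators (see also \cite{Shipman,Liu}). The difficulty is to prove irreducibility. For bulk elastic waves this is a question about a polynomial, settled for generic tensors in \cite{HILV}. For a plate, the dispersion relation is transcendental and depends on the frequency, and no exceptional frequency can be tolerated. Like Kn\"orrer and Trubowitz \cite{KT} for Bloch varieties, we work near infinity, where the frequency is a lower order term. There the curve consists of infinitely many sheets, located by the classical theory of exponential sums \cite{Langer}. We prove that these sheets are all joined, locally by a recurrence argument and globally by the maximum principle.

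The article is organized as follows. Section \ref{SecSetting} describes the problem. In Section \ref{SecDisp} we compute the dispersion relation and define admissible plates. Irreducibility is proved in Section \ref{SecIrr}, and uniqueness and existence in Section \ref{SecWP}. Section \ref{SecAdm}, which depends only on Section \ref{SecDisp}, exhibits the admissible plates. We close with some remarks and an appendix listing the facts from complex analysis that we use. The main results are Theorem \ref{ThmIrr} (irreducibility), Theorems \ref{ThmRellich}--\ref{ThmWP} (absence of trapped modes and well-posedness) and Theorems \ref{ThmCuts}--\ref{ThmClasses} (admissibility).

\section{Setting of the problem}\label{SecSetting}

The reference plate is $\Om:=\{(x,z)\in\R^2\times I\}$, where $I:=(-h;h)$. Its normal is $n:=(0,0,1)$ and its density is one. Its elasticity tensor $C=(C_{ijkl})$ is constant and real, has the usual symmetries, and is positive definite on symmetric matrices. The stress of a displacement $u$ is $\sigma(u)=C\varepsilon(u)$, where $\varepsilon(u)$ is the symmetric gradient. We call the plate \emph{symmetric} if $C$ is invariant under the reflection $z\mapsto-z$. Vectors of $\Cplx^2$ are identified with horizontal vectors of $\Cplx^3$, the dot product is bilinear, and $a\odot b:=(ab^\top+ba^\top)/2$. Displacements take their values in $\Cplx^3$.

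The perturbed plate is a connected open set $D\subset\R^3$ which coincides with $\Om$ for $|x|>L$. We set $D_\varrho:=D\cap\{|x|<\varrho\}$ and assume that $D_{L+1}$ is a finite union of bounded Lipschitz domains. This allows cracks, and ensures Korn's inequality and the compactness of the local embedding of $\mH^1$ in $\mL^2$.

The material of $D$ is piecewise homogeneous in the following sense. Disjoint connected open sets $\mathscr{O}_0,\dots,\mathscr{O}_M$ cover $D$ up to a null set. Each carries a constant positive definite tensor and a constant density $\rho>0$. The set $\mathscr{O}_0$ contains $\Om\cap\{|x|>L\}$ and is made of the reference material. Finally, for each $j\ge1$, some ball of $D$ is covered up to a null set by $\mathscr{O}_0,\dots,\mathscr{O}_j$, and meets both $\mathscr{O}_j$ and some $\mathscr{O}_i$ with $i<j$. In other words, each piece is bonded to the preceding ones.

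For $\om>0$ and $f\in\mL^2(D)$ with bounded support, we study the problem
\begin{equation}\label{Pb}
\left\{\begin{array}{rcll}
-\operatorname{div}\sigma(u)-\om^2\rho\,u&=&f&\mbox{in }D\\
u&=&0&\mbox{on }\Sigma_0\\
\sigma(u)\,n_D&=&0&\mbox{on }\partial D\setminus\Sigma_0.
\end{array}\right.
\end{equation}
Here $n_D$ is the outward normal and $\Sigma_0$ is a possibly empty part of $\partial D\cap\{|x|<L\}$. Solutions belong to $\mH^1(D_\varrho)$ for every $\varrho$ and satisfy (\ref{Pb}) in the variational sense. A \emph{trapped mode} is a non-zero solution in $\mL^2(D)$ with $f=0$. The radiation condition will be given in \S\ref{SubLAP}.

\section{Computation of the dispersion relation}\label{SecDisp}

\subsection{The symbol and the Stroh matrix}

We use the formalism of Stroh \cite{Stroh,Shuvalov}. For $\zeta\in\Cplx^3$ and $\xi\in\Cplx^2$, define, with summation over repeated indices,
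\[
\Gamma(\zeta)_{ik}:=C_{ijkl}\zeta_j\zeta_l,\qquad \sQ:=\Gamma(\xi),\qquad \sR_{ik}:=C_{ijkl}\xi_jn_l,\qquad \sT:=\Gamma(n).
\]
Write $\lambda$ for $\om^2$. The Fourier transform in $x$ turns the problem in $\Om$ into the family of operators $\mathscr{L}(\xi,\lambda):\mH^1(I)\to\mH^1(I)^*$ given by
\[
\langle\mathscr{L}(\xi,\lambda)U,\Phi\rangle=\int_I(i\sR^\top U+\sT U')\cdot\Phi'+(\sQ U-i\sR U'-\lambda U)\cdot\Phi\,dz.
\]
Let $iV:=i\sR^\top U+\sT U'$ be the traction and $Y:=(U,V)$. The equation $\mathscr{L}U=0$ is equivalent to $Y'=iNY$ and $V(\pm h)=0$, where
\[
N(\xi,\lambda):=\begin{pmatrix}-\sT^{-1}\sR^\top&\sT^{-1}\\ \lambda-\sQ+\sR\sT^{-1}\sR^\top&-\sR\sT^{-1}\end{pmatrix}.
\]
With $\sj U:=(U,0)$ and $\st(U,V):=V$, the dispersion relation is therefore $\Delta(\xi,\lambda)=0$, where
\[
\Delta(\xi,\lambda):=\det\big(\st\,e^{2ihN(\xi,\lambda)}\,\sj\big).
\]
The matrix $N$ is symmetric for the non-degenerate bilinear form $[(U,V),(\tilde U,\tilde V)]:=U\cdot\tilde V+V\cdot\tilde U$. It satisfies the scaling relation
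\begin{equation}\label{Scaling}
N(r\theta,\lambda)=r\,S_r\,N(\theta,\lambda/r^2)\,S_r^{-1},\qquad S_r(U,V):=(U,rV).
\end{equation}
The characteristic polynomial of $N(\theta,0)$ is $\det\Gamma(\theta+pn)/\det\sT$. Its eigenvectors are the pairs $(a,b)$ with
\begin{equation}\label{Eigenvectors}
\zeta=\theta+pn,\qquad\Gamma(\zeta)a=0,\qquad b=\big(C(a\odot\zeta)\big)n.
\end{equation}
We call $b$ the traction of the eigenvector.

\begin{lemma}\label{LemAdj}
The operator $\mathscr{L}(\xi,\lambda)$ is invertible if and only if $\Delta(\xi,\lambda)\ne0$. The function $\mathscr{M}:=\Delta\,\mathscr{L}^{-1}$ extends to an entire function of $(\xi,\lambda)$. Both $\Delta$ and $\mathscr{M}$ are of exponential type in $\xi$.
\end{lemma}
\begin{proof}
Write $g\in\mH^1(I)^*$ as $\Phi\mapsto\int_Ig_0\cdot\Phi+g_1\cdot\Phi'$ with $g_0,g_1\in\mL^2(I)$, and now set $iV:=i\sR^\top U+\sT U'-g_1$. Then $\mathscr{L}U=g$ is equivalent to
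\[
Y'=iNY+(\sT^{-1}g_1,\ ig_0-\sR\sT^{-1}g_1),\qquad V(\pm h)=0.
\]
Duhamel's formula reduces this to a linear system for $U(-h)$ with matrix $\st e^{2ihN}\sj$, which we solve by Cramer's rule. By (\ref{Scaling}), we have $\|e^{izN}\|\le c\,e^{c|\xi|}$ for $|z|\le2h$.
\end{proof}

Suppose that the plate is symmetric. Set $J:=\operatorname{diag}(1,1,-1)$ and $S(U,V):=(JU,-JV)$. Then $SNS=-N$, so the eigenvalues of $N$ are of the form $\pm q_1,\pm q_2,\pm q_3$. The symmetric and antisymmetric modes correspond to the zeros of
\[
\Delta_\pm:=\det\big(\st\,e^{ihN}|_{\ker(S\mp1)}\big).
\]
The map $Y(0)\mapsto(V(h),V(-h))$ has determinant $\Delta$, because $\operatorname{tr}N=0$. On $\ker(S\mp1)$ we have $V(-h)=\mp JV(h)$. Hence $\Delta$ is a non-zero constant times $\Delta_+\Delta_-$.

\subsection{Admissible plates}

A \emph{triple} at $\theta\in\Cplx^2\setminus\{0\}$ is a choice $K$ of three of the six eigenvalues of $N(\theta,0)$, listed with multiplicity. We denote its sum by $P_K$ and the complementary triple by $K^c$. If $K$ and $K^c$ have no value in common, let $\Pi_K$ be the corresponding spectral projector and set
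\[
a_K:=\det(\st\,\Pi_K\,\sj).
\]
We say that $K$ is \emph{regular} if $a_K$ is defined and non-zero. For the form $[\cdot,\cdot]$, the map $\Pi_K\sj$ is the transpose of the restriction of $\st$ to the range of $\Pi_K$. So $a_K\ne0$ means that this restriction is injective. For simple eigenvalues it means that the three tractions are linearly independent.

We call the plate \emph{admissible} if it satisfies the following conditions, which involve neither $h$ nor $\om$.
\begin{itemize}
\item[(H1)] At some $\theta$, all twenty triples are regular.
\item[(H2)] Near this $\theta$, the differences $p_j-p_6$, $1\le j\le5$, of the eigenvalues are linearly independent functions over $\Cplx$. For a symmetric plate, we require instead that $q_1,q_2,q_3$ be linearly independent.
\item[(H3)] At every $\theta\ne0$ where there is a multiple eigenvalue, some regular triple $K$ has a sum different from that of every other triple. For a symmetric plate, the triple $-K^c$ is excepted.
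\end{itemize}
The product of the twenty $a_K$ is a rational function of $\theta$. Thus (H1) holds at $\theta=(1,t)$ for all $t$ outside a finite set $E\subset\Cplx$, and so does (H2) by analytic continuation.

The next lemma holds for every plate.

\begin{lemma}\label{LemReal}
1) For $\theta\in\R^2\setminus\{0\}$, the eigenvalues with positive imaginary part form a regular triple.\\
2) For $\om>0$, the real zeros of $\Delta(\cdot,\om^2)$ form a compact set which meets every half-line issuing from the origin. The same is true of $\Delta_\pm(\cdot,\om^2)$ for a symmetric plate.
\end{lemma}
\begin{proof}
1) The characteristic polynomial is real and has no real root, so three eigenvalues lie in the upper half-plane. Let $Y_0$ belong to their spectral subspace, with $\st Y_0=0$. Then $e^{izN}Y_0$ yields a static solution $u=e^{i\theta\cdot x}U(z)$ which decays as $z\to+\infty$ and has no traction on $z=0$. An integration by parts gives $\varepsilon(u)=0$, hence $Y_0=0$.

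2) For real $\xi$, the form of $\mathscr{L}(\xi,0)$ defines a self-adjoint operator with compact resolvent. Its first eigenvalue is continuous in $\xi$, vanishes at $\xi=0$, and tends to infinity with $|\xi|$ by Korn's inequality. This remains true for the symmetric and antisymmetric parts, each of which contains a rigid translation.
\end{proof}

\subsection{Expansion for large wave vectors}

Until the end of Section \ref{SecWP} the plate is admissible. Fix $\om>0$. If the plate is not symmetric, set
\[
F:=\Delta(\cdot,\om^2),\qquad\cE:=\{m\in\{0,1\}^6\,|\,m_1+\dots+m_6=3\},\qquad\mu(t):=2h\,(p_1,\dots,p_6).
\]
If it is symmetric, let $F$ be either of the functions $\Delta_\pm(\cdot,\om^2)$ and set
\[
\cE:=\{0,1\}^3,\qquad\mu(t):=2h\,(q_1,q_2,q_3).
\]
Here the eigenvalues are those of $N((1,t),0)$, labelled locally in $t\in\Cplx\setminus E$. A \emph{face} of $\cE$ is the subset where some real linear form is minimal. We denote by $\Lambda$ the lattice generated by the differences of elements of $\cE$.

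\begin{proposition}\label{PropExp}
For $t$ near any $t_0\in\Cplx\setminus E$ and for large complex $r$, we have
\begin{equation}\label{Expansion}
F(r,rt)=F_0(r,t)\sum_{m\in\cE}a_m(t,1/r)\,e^{ir\,m\cdot\mu(t)},
\end{equation}
where $F_0$ is holomorphic without zeros and the $a_m$ are holomorphic near $(t_0,0)$. Moreover:
\begin{itemize}
\item[(P1)] All $a_m(t,0)$ are non-zero, and $m\mapsto m\cdot\mu(t)$ is non-constant on every face with at least two elements.
\item[(P2)] If $e,e'\in\Lambda$ are linearly independent, so are the functions $e\cdot\mu$ and $e'\cdot\mu$.
\item[(P3)] For a face $\cF$, let $G(w):=\sum_{m\in\cF}a_m(t,0)w^m$. In the torus where all $w_j\ne0$, the set $\{G=0,\ dG=0\}$ is empty or of codimension at least three.
\end{itemize}
\end{proposition}
\begin{proof}
The eigenvalues of $N((1,t),\om^2/r^2)$ are simple and differ from those of $N((1,t),0)$ by $O(r^{-2})$. By (\ref{Scaling}), this difference only contributes factors which are holomorphic in $(t,1/r)$ and tend to one. The second part of (P1) holds because the eigenvalues are distinct. Property (P2) follows from (H2).

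\emph{Non-symmetric plates.} Take eigenvectors which are orthonormal for $[\cdot,\cdot]$, with tractions $b_j$. Then $\st e^{isN}\sj=\sum_je^{isp_j}b_jb_j^\top$. The Cauchy-Binet formula gives (\ref{Expansion}) with $a_m(t,0)=\det(b_j)^2_{m_j=1}$, which is non-zero by (H1).

On a face with at least two elements, $3-k$ coordinates equal one, a further $k\ge1$ ones are chosen freely in a set $B$ with $|B|>k$, and the other coordinates vanish. Up to a monomial factor, $G=\det M(w)$ with $M(w):=\sum_{j\in B}w_j\tilde b_j\tilde b_j^\top$. Here $\tilde b_j\in\Cplx^k$ is the class of $b_j$ modulo the $3-k$ fixed tractions, and any $k$ of the $\tilde b_j$ are independent. Where $\ker M(w)$ is a line $\Cplx v$, the derivatives $\partial_j\det M$ are a fixed non-zero multiple of $(v\cdot\tilde b_j)^2$, so they do not all vanish. It remains to examine the set where $\dim\ker M\ge2$.

If $k=2$, the linear map $w\mapsto M(w)$ is onto the symmetric matrices, so $\{M=0\}$ has codimension three. If $k=3$ and $|B|=4$, Sylvester's inequality gives $\operatorname{rank}M\ge2$ on the torus. If $k=3$ and $|B|\ge5$, the range of $w\mapsto M(w)$ has dimension five or six, because five points with no three collinear impose independent conditions on conics. The symmetric matrices of rank at most one form an irreducible cone of dimension three which lies in no hyperplane. This cone therefore meets the range in codimension three.

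\emph{Symmetric plates.} Let $Y_j$ be an eigenvector for $q_j$, with traction $(b_j',\beta_j)\in\Cplx^2\times\Cplx$. Then $SY_j$ is an eigenvector for $-q_j$ with traction $(-b_j',\beta_j)$, and the $Y_j\pm SY_j$ form a basis of $\ker(S\mp1)$. Computing $\Delta_\pm$ in this basis gives (\ref{Expansion}), where $\sum_ma_m(t,0)w^m$ is a non-zero multiple of
\begin{equation}\label{Gpm}
G_\pm(w)=\sum c_j\,(w_j\pm1)(w_k\mp1)(w_l\mp1),\qquad c_j:=\beta_j\det(b_k',b_l').
\end{equation}
The sum runs over the cyclic permutations $(j,k,l)$ of $(1,2,3)$. The coefficients of $G_\pm$ are, up to sign, the determinants of the tractions of the triples $\{\pm q_1,\pm q_2,\pm q_3\}$. This proves (P1). For the triple $\{q_j,-q_j,\pm q_k\}$, the determinant is, up to sign,
\begin{equation}\label{MixedDet}
2\beta_j\det(b_j',b_k').
\end{equation}
So (H1) also gives $c_1c_2c_3\ne0$.

In the homogeneous coordinates $(u_j:v_j)=(w_j\pm1:w_j\mp1)$, the polynomial (\ref{Gpm}) is $c_1u_1v_2v_3+c_2v_1u_2v_3+c_3v_1v_2u_3$. Its only singular point is $v_1=v_2=v_3=0$. A square face corresponds to fixing, say, $(u_3:v_3)=(1:\pm1)$. This gives a bilinear form of determinant $-c_1c_2\ne0$, whose zero set is smooth. Edges and vertices give no singular point.
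\end{proof}

\section{Irreducibility of the dispersion curve}\label{SecIrr}

We write $Z(f)$ for the zero set of a holomorphic function $f$ of two variables, and ``component'' for ``irreducible component''. We say that $f$ is \emph{reduced} if $df$ vanishes identically on no component of $Z(f)$. In that case the set $\{f=0,\ df=0\}$ is discrete. The goal of this section is the following result.

\begin{theorem}\label{ThmIrr}
Assume that the plate is admissible. For every $\om>0$, the function $F$ is reduced and the curve $Z(F)\subset\Cplx^2$ is irreducible. For a symmetric plate, the curves defined by $\Delta_+$ and $\Delta_-$ are distinct.
\end{theorem}

\subsection{A model problem}

We begin with a lemma which transfers irreducibility from a limit function to its approximations.

\begin{lemma}\label{LemHurwitz}
Let $f$ be entire and reduced, with $Z(f)$ irreducible. Let $f_k$ be holomorphic on balls exhausting $\Cplx^2$, with $f_k\to f$ locally uniformly. Given a compact set, for large $k$ at most one component of $Z(f_k)$ meets it, and $df_k$ does not vanish identically on this component.
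\end{lemma}
\begin{proof}
Take a ball $B$ containing the compact set, such that $df\ne0$ on $Z(f)\cap\partial B$. The manifold $Z(f)\cap\{df\ne0\}$ is connected, so $Z(f)\cap\partial B$ lies in a connected, relatively compact open subset $W$ of it. For large $k$, the zeros of $f_k$ in a thin tubular neighbourhood of $W$ form a graph over $W$, on which $df_k\ne0$. This graph contains $Z(f_k)\cap\partial B$. A component which meets $B$ is connected and not compact. It therefore meets $\partial B$, and contains the graph.
\end{proof}

Far from the origin, $F$ will be close to exponential sums of the following type. Let $d\ge2$, and let $\cF\subset\Z^d$ be a finite set of at least three points. We assume that no three of them are collinear and that their differences are primitive vectors. Let $\ell=(\ell_1,\dots,\ell_d)$ be linear forms on $\Cplx^2$ with real coefficients, and set $\ell_m:=m\cdot\ell$. We assume that
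\begin{equation}\label{Irrational}
\ell_e\mbox{ and }\ell_{e'}\mbox{ are linearly independent whenever }e,e'\in\Z^d\mbox{ are.}
\end{equation}
Let $G(w)=\sum_{m\in\cF}g_mw^m$ have non-zero coefficients and the property stated in (P3). For $\alpha$ in the compact torus $\mathbb{T}^d:=\{|\alpha_1|=\dots=|\alpha_d|=1\}$, set
\[
f_\alpha(\eta):=\sum_{m\in\cF}g_m\,\alpha^m\,e^{i\ell_m(\eta)},\qquad\eta\in\Cplx^2.
\]
A translation of $\eta$ by $x\in\R^2$ replaces $\alpha$ with $\alpha e^{i\ell(x)}$.

\begin{proposition}\label{PropModel}
For every $\alpha\in\mathbb{T}^d$, the function $f_\alpha$ is reduced and $Z(f_\alpha)$ is irreducible. Moreover, $Z(f_\alpha)$ meets a ball independent of $\alpha$.
\end{proposition}
\begin{proof}
\emph{Step 1. Zeros with large imaginary part.} Write $y:=\Im\eta$. By (\ref{Irrational}), there is $c>0$ such that
\begin{equation}\label{ThreePoints}
\max\big(|\ell_{m'-m}(y)|,|\ell_{m''-m}(y)|\big)\ge c|y|\qquad\mbox{for distinct }m,m',m''\in\cF.
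\end{equation}
At a zero of $f_\alpha$, the two largest terms, with indices $m$ and $m'$, have comparable moduli. So $\ell_e(y)=O(1)$ for $e:=m'-m$. If $|y|$ is large, (\ref{ThreePoints}) then gives $\ell_{m''-m}(y)\ge c|y|$ for all other $m''$. It follows that $[\ell_m,\ell_{m'}]$ is a side of the convex polygon spanned by the forms $\ell_m$, $m\in\cF$, and that $y$ lies at bounded distance from the ray of its inner normal.

For this side, choose real linear coordinates $s=\ell_e(\eta)$ and $\tau$ such that each $\ell_{m''-m}$ has a positive coefficient on $\tau$. For bounded $\Im s$, the equation $f_\alpha=0$ reads $g_m+g_{m'}\alpha^ee^{is}=O(e^{-c'\Im\tau})$. By Rouch\'e's theorem, its solutions are simple in $s$ and form graphs
\begin{equation}\label{Strands}
s=s_\alpha+2\pi\nu+O(e^{-c'\Im\tau}),\qquad\Im\tau>\tau_0,\quad\nu\in\Z,
\end{equation}
with $s_\alpha$ bounded and all constants uniform in $\alpha$ and $\nu$. We call these graphs the \emph{strands} of the side. Every zero with large $|y|$ lies on a strand. Each side has a strand which meets a fixed ball, which proves the last assertion.

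The function $|y|$ is unbounded on every component. Otherwise $\Re(-\eta\cdot\eta)=|y|^2-|\Re\eta|^2$ would attain its maximum on that component and be constant there, and the component would be compact. Thus every component contains a strand, and $f_\alpha$ is reduced.

Let $\mathcal{N}$ be the union of the complex lines $\{\ell_e\in2\pi\Z\}$, where $e$ runs over the sides. From (\ref{Strands}) we obtain the following property.
\begin{itemize}
\item[$(*)$] If $a_k,b_k\in Z(f_\alpha)$, $a_k-b_k\to v$ and $|\Im a_k|\to\infty$, then $v\in\mathcal{N}$. If moreover $v=0$, then $a_k$ and $b_k$ lie on the same strand for large $k$.
\end{itemize}

\emph{Step 2. The set $Z(f_\alpha)$ is connected.} Split its components into two non-empty families, with unions $Y_1$ and $Y_2$, and set $\mathcal{D}:=\{a-b\,|\,a\in Y_1,\ b\in Y_2\}$. We must show that $0\in\mathcal{D}$. We claim that
\begin{equation}\label{Claim}
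\mbox{if }v\in\overline{\mathcal{D}}\mbox{ and either }v=0\mbox{ or }v\notin\mathcal{N},\mbox{ then }v\mbox{ is an interior point of }\mathcal{D}.
\end{equation}
Take $a_k\in Y_1$ and $b_k\in Y_2$ with $a_k-b_k\to v$. By $(*)$, $\Im a_k$ is bounded. Set $x_k:=\Re a_k$. Along a subsequence, $f_\alpha(x_k+\cdot)\to f_\beta$ for some $\beta\in\mathbb{T}^d$, while $a_k-x_k\to a$ and $b_k-x_k\to b=a-v$.

Choose linear coordinates such that $f_\beta$ does not vanish identically on the vertical lines through $a$ and $b$. In a small bidisc centred at the origin, the curves $Y_1-x_k-a$ and $Y_2-x_k-b$ are then the zero sets of Weierstrass polynomials $W_{1,k}$ and $W_{2,k}$, of bounded degree and with bounded coefficients. By Montel's theorem we may assume that they converge to $W_1$ and $W_2$. These limits vanish at the origin and divide $f_\beta(a+\cdot)$ and $f_\beta(b+\cdot)$ respectively. If $v=0$, their product divides $f_\beta(a+\cdot)$.

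The curves $Z(W_1)$ and $Z(W_2)$ have no common component. For $v=0$ this holds because $f_\beta$ is reduced. For $v\notin\mathcal{N}$, a common component would give a component $Y$ of $Z(f_\beta)$ with $Y-v\subset Z(f_\beta)$. Since $Y$ contains a strand, this contradicts $(*)$ for $f_\beta$. So the resultant of $W_1$ and $W_2$ has an isolated zero at the origin. By Rouch\'e's theorem, for one large $k$ and all small $v'$, the resultant of $W_{1,k}$ and $W_{2,k}(\cdot-v')$ has a zero too. This means that $v+v'\in\mathcal{D}$, and proves (\ref{Claim}).

The polygon has non-parallel sides, so we can find a strand in $Y_1$ and a strand in $Y_2$ belonging to non-parallel sides. Their tangents are transverse for large $\Im\tau$. Hence $\mathcal{D}$ has interior points and is not contained in $\mathcal{N}$. By (\ref{Claim}), $\mathcal{D}\setminus\mathcal{N}$ is open and closed in the connected set $\Cplx^2\setminus\mathcal{N}$, so it is the whole of it. Thus $0\in\overline{\mathcal{D}}$, and (\ref{Claim}) gives $0\in\mathcal{D}$.

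\emph{Step 3. The set $Z(f_{\alpha^*})$ is irreducible for some $\alpha^*$.} Set $g(\vartheta):=G(e^{i\vartheta})$ for $\vartheta\in\Cplx^d$. Let $\varpi:\Cplx^d\to\Cplx^{d-2}$ be a linear surjection with real coefficients and kernel $\ell(\Cplx^2)$. Let $\Sigma$ be the analytic set where $g=0$ and $dg$ vanishes on $\ker\varpi$. For real $\vartheta$ and $\alpha=e^{i\vartheta}$, the functions $f_\alpha$ and $df_\alpha$ have a common zero if and only if $\varpi(\vartheta)\in\varpi(\Sigma)$.

If $d=2$, the set $\Sigma$ is empty by (P3). If $d\ge3$, the rank of $\varpi$ on each smooth stratum of $\Sigma$ is at most $d-3$. On strata where $dg=0$ this follows from (P3). On the others, the tangent space lies in the hyperplane $\ker dg$, which contains $\ker\varpi$. By fact (A3) of the appendix, $\varpi(\Sigma)$ does not contain $\R^{d-2}$. So $Z(f_{\alpha^*})$ is smooth for some $\alpha^*$. It is connected by Step 2, hence irreducible.

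\emph{Step 4. Passage to every $\alpha$.} Fix $\alpha$ and a side, with vector $e$. After a real translation of $f_{\alpha^*}$, we may assume that $(\alpha^*)^e=\alpha^e$. Consider the group $\{e^{i\ell(x)}\,|\,x\in\R^2,\ \ell_e(x)=0\}$. By (\ref{Irrational}), and since $e$ is primitive, its annihilator is $\Z e$. By Kronecker's theorem it is dense in $\{\beta\in\mathbb{T}^d\,|\,\beta^e=1\}$. Hence there are real $x_k$ with
\[
\ell_e(x_k)=0\qquad\mbox{and}\qquad f_\alpha(x_k+\cdot)\to f_{\alpha^*}.
\]
These translations do not change the coordinate $s$. So any two given strands of this side, translated by $-x_k$, meet a compact set independent of $k$. For each $k$, so does some translated strand of every other side. By Lemma \ref{LemHurwitz}, the strands of this side all lie in one component, which also contains a strand of every other side. As the side was arbitrary, one component contains all the strands, and by Step 1 there is no other.
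\end{proof}

\subsection{Local study at infinity}

A \emph{direction} is a point $\chi=(t,\phi)$ of $(\Cplx\setminus E)\times(\R/2\pi\Z)$. It represents the ray $\R_+e^{i\phi}(1,t)$. Let $\cF(\chi)$ be the face of $\cE$ on which $\Im(e^{i\phi}m\cdot\mu(t))$ is minimal. It indexes the dominant terms of (\ref{Expansion}). Set
\[
\Theta:=\{\chi\,|\,\cF(\chi)\mbox{ has at least two elements}\}.
\]
This set is closed, and by (P1) its fibres over $\Cplx\setminus E$ are finite. We call $\chi\in\Theta$ \emph{simple} if $\cF(\chi)$ has two elements, and a \emph{junction} otherwise.

For a union $Y$ of components of $Z(F)$, let $\Theta(Y)$ be the set of directions which are limits of $(t_k,\arg r_k)$ with $(r_k,r_kt_k)\in Y$ and $|r_k|\to\infty$. It is a closed subset of $\Theta$.

Near a simple direction, with $\cF=\{m,m'\}$ and $e=m'-m$, the equation $F=0$ reads
\begin{equation}\label{Binomial}
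e^{ir\,e\cdot\mu(t)}=-a_m(t,0)/a_{m'}(t,0)+o(1),\qquad|r|\to\infty.
\end{equation}
By Rouch\'e's theorem, its large solutions form a sequence of holomorphic graphs $r=2\pi\nu/(e\cdot\mu(t))+O(1)$ over a fixed disc. Each graph lies in one component. Therefore
\begin{equation}\label{AllOrNothing}
\mbox{near a simple direction, }\Theta(Y)\mbox{ is either empty or equal to }\Theta.
\end{equation}

To treat junctions, we say that $t\in\Cplx\setminus E$ is \emph{generic} if the following two conditions hold.
\begin{itemize}
\item[$i)$] For all linearly independent $e,e'\in\Lambda$, neither $e\cdot\mu$ nor the Wronskian of $e\cdot\mu$ and $e'\cdot\mu$ vanishes at $t$.
\item[$ii)$] For no sublattice $\Lambda'$ of $\Lambda$ is $t$ an isolated point of the set where the numbers $e\cdot\mu$, $e\in\Lambda'$, lie on one real line through the origin.
\end{itemize}
By (P2), only countably many $t$ are not generic.

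\begin{proposition}\label{PropLocal}
Let $(t_0,\phi_0)$ be a junction, with $t_0$ generic. Then all sufficiently large zeros of $F$ whose direction is close to $(t_0,\phi_0)$ lie in one component of $Z(F)$, on which $dF$ does not vanish identically.
\end{proposition}
\begin{proof}
\emph{Step 1. Choice of coordinates.} Translate $\cF:=\cF(t_0,\phi_0)$ so that it contains $0$. Identify the lattice it generates with $\Z^d$, by means of a basis $e_1,\dots,e_d$. The points of $\cE$ are vertices of a unit cube. So no three points of $\cF$ are collinear, their differences are primitive, and $d\ge2$. Property (P3) is preserved by this identification, which corresponds to a surjective homomorphism of tori.

The functions $\Phi_m:=r\,m\cdot\mu(t)$, $m\in\Z^d$, are homogeneous of degree one in $\xi=(r,rt)$. They are real at $\xi_0:=e^{i\phi_0}(1,t_0)$. By $i)$, we can take $\eta:=(\Phi_{e_1},\Phi_{e_2})$ as coordinates in a conic neighbourhood of $\xi_0$. The image $\eta_0$ of $\xi_0$ is real. The ratio $\Phi_m/\eta_1$ is a holomorphic function of $\eta_2/\eta_1$. By $ii)$, it is real along a non-stationary sequence of real points converging to the value at $\eta_0$, and hence at all nearby real points. Thus \emph{$\Phi_m$ is real for real $\eta$}. The forms $\ell_m:=d\Phi_m(\eta_0)$ are therefore real, and they satisfy (\ref{Irrational}) by $i)$.

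Introduce the convex sets
\[
\mathcal{C}_\eps:=\{\varrho(\eta_0+v)\,|\,\varrho>1/\eps,\ v\in\Cplx^2,\ |v|<\eps\}.
\]
For small $\eps$, the terms of (\ref{Expansion}) outside the face are exponentially smaller on $\mathcal{C}_\eps$ than the term of index $0$. We absorb them in its coefficient. Up to a factor without zeros, $F$ becomes
\[
\tilde F(\eta)=\sum_{m\in\cF}c_m(\eta)\,e^{i\Phi_m(\eta)}.
\]
Set $g_m:=a_m(t_0,0)$ and $y:=\Im\eta$. On $\mathcal{C}_\eps$ we have
\begin{equation}\label{ConeEst}
\begin{gathered}
c_m=g_m+O(\eps),\qquad dc_m=O(\eps),\\
d\Phi_m=\ell_m+O(\eps),\qquad\Im\Phi_m(\eta)=\ell_m(y)+O(\eps|y|).
\end{gathered}
\end{equation}
The second estimate is Cauchy's inequality. The last follows by integrating the third from $\Re\eta$ to $\eta$.

\emph{Step 2. Moving towards the real plane.} Consider a zero in $\mathcal{C}_\eps$ with $|y|\ge R$, where $\eps$ is small and $R$ is large. Let $m,m'$ index the two largest terms, and set $e:=m'-m$. By (\ref{ConeEst}) we have $\ell_e(y/|y|)=O(\eps+1/R)$. By (\ref{ThreePoints}), the other terms are smaller by a factor $O(e^{-cR/2})$. The two largest terms thus nearly cancel, and
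\[
d\tilde F=c_{m'}e^{i\Phi_{m'}}\big(i\ell_e+O(\eps+1/R)\big).
\]
So the curve $Z(\tilde F)$ is smooth at this point, and the unit vector $iy/|y|$, which is the gradient of $|y|$, is almost tangent to it. Fix $\eps$ and $R$ so that the gradient of $|y|$ along the curve has length at least $1/2$. We also require every $f_\alpha$ to have a zero in the ball $B(0,R)$, as Proposition \ref{PropModel} allows.

Let $\delta<\eps$, and take a zero in $\mathcal{C}_{\delta/3}$ with $|y|>R$. Steepest descent of $|y|$ along the curve leads from it to a zero with $|y|=R$. The path has length at most $2|y|$, so it stays in $\mathcal{C}_\delta$. It consists of smooth points, so it stays in one component. It therefore suffices to consider the zeros in $\mathcal{C}_\delta$ with $|y|\le R$.

\emph{Step 3. Zeros near the real plane.} If $x_k\in\mathcal{C}_{\delta_k}$ are real and $\delta_k\to0$, then (\ref{ConeEst}) shows that a subsequence of $\tilde F(x_k+\cdot)$ converges to some $f_\alpha$. By Proposition \ref{PropModel} and Lemma \ref{LemHurwitz}, the following therefore holds for small $\delta$ and every real $x\in\mathcal{C}_\delta$. The curve meets $B(x,R+1)$, only one component $W(x)$ meets $B(x,R+2)$, and $dF\not\equiv0$ on $W(x)$. Then $W(x)=W(x')$ for $|x-x'|<1$, so $W$ is constant on the convex set $\mathcal{C}_\delta\cap\R^2$.
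\end{proof}

\subsection{Global study at infinity}

We now connect the different parts of $\Theta$.

\begin{lemma}\label{LemSupport}
Let $\chi=(t_0,\phi_0)\in\Theta$. There are $e_\chi\in\Lambda$ with $e_\chi\cdot\mu(t_0)\ne0$, and a harmonic function $\psi_\chi$ near $t_0$, such that $\psi_\chi(t_0)=\phi_0$ and $e^{i\psi_\chi}\,e_\chi\cdot\mu$ is real, with the following property. For small $\delta>0$ and $t$ close enough to $t_0$, the fibre of $\Theta$ over $t$ meets both $(\phi_0-\delta;\psi_\chi(t)]$ and $[\psi_\chi(t);\phi_0+\delta)$.
\end{lemma}
\begin{proof}
For small $\delta$, the faces $\cF(t_0,\phi_0\pm\delta)$ are single points $m^\pm$, independent of $\delta$. The numbers $m^\pm\cdot\mu(t_0)$ are the two ends of the segment spanned by the $m\cdot\mu(t_0)$, $m\in\cF(\chi)$. They are distinct by (P1). Take $e_\chi:=m^+-m^-$, which determines $\psi_\chi$. For $t$ near $t_0$, the point $m^\pm$ is still the only minimizer at the angle $\phi_0\pm\delta$. It is not the only minimizer at the angle $\psi_\chi(t)$, where $m^+$ and $m^-$ give the same value. So each of the two intervals contains an angle with several minimizers.
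\end{proof}

By (P2), the set of $t$ which lie below a junction is nowhere dense. Over any other $t$, the polygon spanned by the $m\cdot\mu(t)$ is not a segment, so the fibre of $\Theta$ has at least three points. Lemma \ref{LemSupport} shows that the projection of $\Theta$ is open, so simple directions are dense in $\Theta$. By (\ref{Binomial}), it follows that $\Theta(Z(F))=\Theta$.

\begin{lemma}\label{LemAngle}
Let $O$ be an open subset of $\Cplx\setminus E$ with countable complement. Let $\Theta^2_O$ be the set of pairs of points of $\Theta$ lying over the same $t\in O$. Let $\mathcal{P}\subset\Theta^2_O$ be non-empty, open, closed, symmetric and disjoint from the diagonal. Then $\mathcal{P}$ projects onto $O$, and the two angles of each pair in $\mathcal{P}$ differ by $\pi$.
\end{lemma}
\begin{proof}
The projection of $\mathcal{P}$ is closed because the circle is compact, and open by Lemma \ref{LemSupport}. As $O$ is connected, it is the whole of $O$. Let $\gamma(t)\in(0;\pi]$ be the smallest counterclockwise angle from $\chi$ to $\chi'$, over the pairs $(\chi,\chi')\in\mathcal{P}$ above $t$. This function is lower semicontinuous.

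Let $(\chi,\chi')$ realize the minimum at $t_0$. For nearby $t$, Lemma \ref{LemSupport} gives a point of $\Theta$ near $\chi$ with angle at least $\psi_\chi(t)$, and a point near $\chi'$ with angle at most $\psi_{\chi'}(t)$. These form a pair of $\mathcal{P}$. Hence
\[
\gamma\le\psi_{\chi'}-\psi_\chi\quad\mbox{near }t_0,\mbox{ with equality at }t_0.
\]
So $\gamma$ is superharmonic. It is bounded, hence constant by (A4). The harmonic function $\psi_{\chi'}-\psi_\chi$ then has a local minimum and is constant. Therefore $(e_\chi\cdot\mu)/(e_{\chi'}\cdot\mu)$ is constant. By (P2) the vectors $e_\chi$ and $e_{\chi'}$ are collinear, which gives $\gamma=\pi$. The conclusion follows from the symmetry of $\mathcal{P}$.
\end{proof}

\begin{proposition}\label{PropGlobal}
The curve $Z(F)$ is the union of one component on which $dF\not\equiv0$ and of a possibly empty algebraic curve.
\end{proposition}
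\begin{proof}
First, there is a junction $\chi_*$ over a generic point $t_*$. Otherwise, let $O$ be the set of $t$ which lie below no junction. It is open and has countable complement. Over $O$, the set $\Theta$ is locally a graph, so the complement of the diagonal is open and closed in $\Theta^2_O$. Since the fibres have at least three points, this contradicts Lemma \ref{LemAngle}.

Let $Z_*$ be the component which Proposition \ref{PropLocal} attaches to $\chi_*$, and let $Y$ be the union of all the others. Then $\chi_*\notin\Theta(Y)$. By (\ref{AllOrNothing}) and Proposition \ref{PropLocal}, the boundary of $\Theta(Y)$ in $\Theta$ lies over non-generic points. Remove its projection from $\Cplx\setminus E$. We obtain an open set $O\ni t_*$ with countable complement, over which $\Theta(Y)$ is open and closed in $\Theta$.

Suppose that $\Theta(Y)$ has a point over $O$. Then it projects onto $O$, and in particular has a point over $t_*$. Lemma \ref{LemAngle} therefore applies to the set of pairs with exactly one member in $\Theta(Y)$. It shows that every fibre over $O$ consists of two opposite angles, which is false.

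Thus $\Theta(Y)$ has no point over $O$. So there are $R,\delta>0$ such that $Y$ contains no point $(r,rt)$ with $|r|>R$ and $|t-t_*|<\delta$. This means that $|\xi_1|\le R+|\xi_2-t_*\xi_1|/\delta$ on $Y$. By (A2), $Y$ is algebraic.
\end{proof}

\subsection{Exclusion of algebraic components}

\begin{proposition}\label{PropAlg}
The function $\Delta(\cdot,\om^2)$ vanishes identically on no algebraic curve.
\end{proposition}
\begin{proof}
Let $\mathbb{K}$ be the algebraically closed field of convergent Puiseux series at $r=\infty$. An algebraic curve has a branch $\xi=r\theta(r)$ with $\theta\in\mathbb{K}^2$ and $\theta(r)\to\theta_0\ne0$. Set $N_r:=N(\theta(r),\om^2/r^2)$. We use (\ref{Scaling}) and the Jordan decomposition, over $\mathbb{K}$, of the operator induced by $N_r$ on $\bigwedge^3\mathbb{K}^6$. Along the branch this gives
\begin{equation}\label{OnBranch}
\Delta=r^3\sum_PA_P(r)\,e^{2ihrP(r)},\qquad A_P\in\mathbb{K},
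\end{equation}
where $P$ runs over the sums of three eigenvalues of $N_r$. A triple $K$ at $\theta_0$ which has no value in common with $K^c$ continues to a triple of $N_r$, and contributes $a_K(r)e^{2ihrP_K(r)}$ to this sum.

Suppose that (\ref{OnBranch}) vanishes identically. Then so does the sum of the terms with any given limit $P(\infty)$. Indeed, write each exponent as a polynomial in a root of $r$, without constant term, plus a bounded element of $\mathbb{K}$. The exponential of the bounded part belongs to $\mathbb{K}$. Along a suitable ray, the real parts of distinct polynomials separate like positive powers of $|r|$. So their exponentials are linearly independent over $\mathbb{K}$.

If the eigenvalues at $\theta_0$ are simple, then $a_K=\det(b_j)^2_{j\in K}$, where the six tractions $b_j(r)$ span $\mathbb{K}^3$. Choose $c\in\Cplx$ such that the weights $\Re(c\,p_j(\theta_0))$ are distinct. Among the bases extracted from the $b_j$, exactly one has maximal total weight, namely the one given by the greedy algorithm. Its term is the only non-zero term with its value of $P(\infty)$, a contradiction.

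If there is a multiple eigenvalue at $\theta_0$, take the triple $K$ given by (H3). Then $a_K(r)\not\equiv0$. The only other triple which can have the same limit is $-K^c$, for a symmetric plate. In that case $P_{-K^c}=P_K$ for all $r$. The identity $\st\sj=0$ gives $a_{K^c}=-a_K$, and $\Pi_{-K}=S\Pi_KS$ gives $a_{-K}=-a_K$. So $a_{-K^c}=a_K$, and the two terms add up. This is again a contradiction.
\end{proof}

\noindent\textit{Proof of Theorem \ref{ThmIrr}.} The first assertion follows from Propositions \ref{PropGlobal} and \ref{PropAlg}. For a symmetric plate, we have $G_-(w)=-G_+(-w)$ in (\ref{Gpm}). So the leading terms on the right of (\ref{Binomial}) are opposite for $\Delta_+$ and $\Delta_-$, and the two curves differ.\hfill$\square$

\begin{corollary}\label{CorArcs}
For every $\om>0$, the function $\Delta(\cdot,\om^2)$ is reduced. Each component of its zero set contains a real-analytic arc of $\R^2$ on which $d_\xi\Delta\ne0$.
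\end{corollary}
\begin{proof}
By Theorem \ref{ThmIrr}, $\Delta$ is reduced. By Lemma \ref{LemReal}, each of the one or two components has uncountably many real points. Take a non-isolated one at which $d_\xi\Delta\ne0$. Near it the curve is the graph of a holomorphic function which is real on a sequence of real points accumulating there. This function is therefore real on an interval.
\end{proof}

\section{Uniqueness and well-posedness}\label{SecWP}

\subsection{Source term problem in the reference plate}

Let $A:\mH^1(\Om)\to\mH^1(\Om)^*$ be the elasticity operator of the reference plate. Let $g\in\mH^1(\Om)^*$ have bounded support. Its Fourier transform $\hat g$ in $x$ is entire and of exponential type. By Lemma \ref{LemAdj}, so is
\[
\Psi_g(\xi):=\mathscr{M}(\xi,\om^2)\,\hat g(\xi)\in\mH^1(I).
\]
The next lemma follows the scheme of \cite{KV}.

\begin{lemma}\label{LemDivision}
If $\Psi_g$ vanishes on the arcs of Corollary \ref{CorArcs}, there is $w\in\mH^1(\Om)$ with bounded support such that $(A-\om^2)w=g$.
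\end{lemma}
\begin{proof}
By (A1), $\Psi_g$ vanishes on every component of $Z(\Delta)$, and $\Psi_g/\Delta$ is entire. It is of exponential type by (A5). For large real $\xi$ it equals $\mathscr{L}^{-1}\hat g$, and Korn's inequality makes $\mathscr{L}$ uniformly coercive there for the norm $|\xi|\,\|U\|_{\mL^2(I)}+\|U'\|_{\mL^2(I)}$. So $\Psi_g/\Delta=\hat w$ with $w\in\mH^1(\Om)$. The support of $w$ is bounded by the Paley-Wiener theorem.
\end{proof}

\begin{theorem}\label{ThmRellich}
Assume that the plate is admissible, and let $\om>0$. Let $u$ be locally $\mH^1$ up to the faces in $\Om\cap\{|x|>L\}$, and solve $\operatorname{div}\sigma(u)+\om^2u=0$ there, with no traction on the faces. If
\begin{equation}\label{Decay}
\int_{\Om\cap\{L+1<|x|<\varrho\}}|u|^2\,dx\,dz=o(\varrho)\qquad\mbox{as }\varrho\to+\infty,
\end{equation}
then $u=0$.
\end{theorem}
\begin{proof}
Let $\kappa(x)$ be smooth, equal to $0$ for $|x|<L+1$ and to $1$ for $|x|>L+2$. Set $v:=\kappa u$. Then $g:=(A-\om^2)v$ has bounded support. By local energy estimates, $v$ is a tempered distribution in $x$ with values in $\mH^1(I)$. Applying $\mathscr{M}$ to $\mathscr{L}\hat v=\hat g$, we get $\Delta\hat v=\Psi_g$.

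We now argue as in \cite{AH}. Let $\varphi_\eps(\xi)=\eps^{-2}\varphi(\xi/\eps)$ be a non-negative mollifier supported in $|\xi|\le\eps$. Plancherel's formula and (\ref{Decay}) give
\begin{equation}\label{Mollified}
\|\hat v*\varphi_\eps\|^2_{\mL^2(\R^2\times I)}=o(1/\eps).
\end{equation}
Suppose that $\Psi_g(\xi_0)\ne0$ at a point of one of the arcs, and let $s$ be the signed distance to this arc. Near $\xi_0$ and for $s\ne0$, we have $\hat v=W/s$, where $W$ is continuous and $W(\xi_0)\ne0$. Hence $\|\hat v*\varphi_\eps\|_{\mL^2(I)}\ge c/\eps$ on the part of the strip $2\eps<s<3\eps$ near $\xi_0$. This part has area at least $c\eps$, which contradicts (\ref{Mollified}).

So Lemma \ref{LemDivision} applies, and $\hat v-\hat w$ is supported in the real zero set of $\Delta$. This is a compact real-analytic set of dimension at most one, so its $\eps$-neighbourhood has area $O(\eps)$. By (\ref{Mollified}) and the Cauchy-Schwarz inequality, $(\hat v-\hat w)*\varphi_\eps\to0$ in $\mL^1$. Thus $v=w$, and $u$ vanishes for large $|x|$. Being analytic in a connected set, it vanishes identically.
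\end{proof}

\subsection{Absence of trapped modes in the perturbed plate}

\begin{theorem}\label{ThmNoTrap}
Assume that the reference plate is admissible, and let $D$ be any perturbed plate as in Section \ref{SecSetting}. For every $\om>0$, the only solution of (\ref{Pb}) with $f=0$ which satisfies (\ref{Decay}) is $u=0$. In particular, $D$ has no trapped mode.
\end{theorem}
\begin{proof}
By Theorem \ref{ThmRellich} and analyticity, $u=0$ in $\mathscr{O}_0$. Suppose that $u=0$ in $\mathscr{O}_0,\dots,\mathscr{O}_{j-1}$, and consider the ball attached to $\mathscr{O}_j$ in Section \ref{SecSetting}. In this ball, $u$ is a weak solution of the system with the constant coefficients of $\mathscr{O}_j$. It is therefore analytic there, and it vanishes on an open subset. Hence it vanishes in the ball, and then in $\mathscr{O}_j$.
\end{proof}

\subsection{Radiation condition and limiting absorption principle}\label{SubLAP}

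Set $\mathscr{R}(\lambda):=(A-\lambda)^{-1}$. The operator $A$ is a direct integral, over $\xi\in\R^2$, of self-adjoint operators whose resolvents are compact and analytic in $\xi$, and whose first eigenvalue tends to infinity with $|\xi|$. For such operators, the Mourre theory of G\'erard and Nier (\cite{GN}, as corrected in \cite{GN2}) gives the following result. There is a locally finite set $\mathcal{T}\subset\R$ of \emph{thresholds} such that $\langle x\rangle^{-1}\mathscr{R}(\lambda)\langle x\rangle^{-1}$, where $\langle x\rangle:=(1+|x|^2)^{1/2}$, extends continuously in the operator norm of $\mL^2(\Om)$ from $\Im\lambda>0$ to $\R\setminus\mathcal{T}$.

The operator $\mathscr{R}(-1)$ preserves polynomial weights, and
\[
\mathscr{R}(\lambda)=\mathscr{R}(-1)+(\lambda+1)\mathscr{R}(-1)^2+(\lambda+1)^2\mathscr{R}(-1)\mathscr{R}(\lambda)\mathscr{R}(-1).
\]
So the same continuity holds from the elements of $\mH^1(\Om)^*$ supported in a fixed bounded set into $\mH^1$ of any bounded set. For $\om^2\notin\mathcal{T}$, we say that $u$ is \emph{outgoing} if it coincides for large $|x|$ with $\mathscr{R}(\om^2+i0)g$, for some $g\in\mH^1(\Om)^*$ with bounded support. Neither $\mathcal{T}$ nor this definition involves the defect.

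\begin{theorem}\label{ThmWP}
Under the assumptions of Theorem \ref{ThmNoTrap}, let $\om^2\in(0;+\infty)\setminus\mathcal{T}$. For every $f\in\mL^2(D)$ with bounded support, Problem (\ref{Pb}) has exactly one outgoing solution. It depends continuously on $f$ in each $\mH^1(D_\varrho)$, and it is the limit in these spaces of the solutions with $\om^2$ replaced by $\om^2+i\gamma$, $\gamma\to0^+$. Moreover, the spectrum of the elasticity operator of $D$ is purely absolutely continuous.
\end{theorem}
\begin{proof}
\emph{Uniqueness.} Let $u$ solve (\ref{Pb}) with $f=0$ and coincide for large $|x|$ with $v:=\mathscr{R}(\om^2+i0)g$. Let $\psi(x)$ be a real cut-off function equal to one on a large disc. Test the equations for $u$ and $v$ with $\psi\overline u$ and $\psi\overline v$, and take imaginary parts. The remaining integrals are over the support of $\nabla\psi$, where $u=v$. Hence $\Im\langle g,\overline v\rangle=0$.

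Set $v_\gamma:=\mathscr{R}(\om^2+i\gamma)g$. Then
\[
\gamma\|v_\gamma\|^2_{\mL^2(\Om)}=-\Im\langle g,\overline{v_\gamma}\rangle\to0.
\]
Suppose that $\Psi_g(\xi_0)\ne0$ at a point of one of the arcs. Within distance $\gamma$ of the arc, we have $\Delta(\xi,\om^2+i\gamma)=O(\gamma)$. So $\|\hat v_\gamma\|_{\mL^2(I)}\ge c/\gamma$ on a set of area $c\gamma$, which is a contradiction. By Lemma \ref{LemDivision}, $g=(A-\om^2)w$ with $w$ of bounded support. Then $v_\gamma=w+i\gamma\mathscr{R}(\om^2+i\gamma)w$ tends locally to $w$. So $u$ vanishes for large $|x|$, and $u=0$ by Theorem \ref{ThmNoTrap}.

\emph{Existence.} Fix $L'>L+3$ such that $f$ is supported in $D_{L'}$. Let $\Re\lambda$ vary in a compact subset of $(0;+\infty)\setminus\mathcal{T}$, with $0<\Im\lambda\le1$. Let $u_\lambda\in\mH^1(D)$ be the solution with $\om^2$ replaced by $\lambda$. The local energy estimate and Korn's inequality give
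\begin{equation}\label{LocalEst}
\|u_\lambda\|_{\mH^1(D_\varrho)}\le c_\varrho\big(\|u_\lambda\|_{\mL^2(D_{L'})}+\|f\|_{\mL^2(D)}\big)
\end{equation}
for $\varrho=L+2$. With $\kappa$ as above, $\kappa u_\lambda=\mathscr{R}(\lambda)g_\lambda$, where $g_\lambda$ is supported in $|x|\le L'$ and is bounded by the right-hand side of (\ref{LocalEst}). Hence (\ref{LocalEst}) holds for every $\varrho$.

We claim that $\|u_\lambda\|_{\mL^2(D_{L'})}\le c\|f\|_{\mL^2(D)}$. Otherwise there is a sequence along which the left-hand side equals one, $f\to0$, and $\lambda$ tends to a real limit. By (\ref{LocalEst}), a subsequence converges weakly in each $\mH^1(D_\varrho)$ and strongly in $\mL^2(D_{L'})$. The limit is a non-zero solution of the homogeneous problem. It is outgoing, since we can pass to the limit in $\kappa u_\lambda=\mathscr{R}(\lambda)g_\lambda$. This contradicts uniqueness.

The same compactness argument now shows that $u_{\om^2+i\gamma}$ converges to the unique outgoing solution. The local energy estimate makes the convergence strong. Finally, the uniform bound on the resolvent excludes singular spectrum outside the countable set $\mathcal{T}\cup\{0\}$. This set contains no eigenvalue, by Theorem \ref{ThmNoTrap} and because rigid motions are not square integrable.
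\end{proof}

\section{Verification of the assumptions}\label{SecAdm}

\subsection{Generic cuts of a crystal}

Here the material is fixed and the normal $n$ varies. The \emph{characteristic sextic} is the curve $X:=\{\det\Gamma(\zeta)=0\}$ of the complex projective plane. It has no real point. The eigenvalues of $N(\theta,0)$ correspond to the intersections of $X$ with the line joining $n$ to $\theta$.

\begin{theorem}\label{ThmCuts}
Assume that $X$ is smooth. Then the plate with normal $n$ is admissible for all $n$ outside a proper algebraic subset of the unit sphere.
\end{theorem}
\begin{proof}
Only finitely many lines, the bitangents and the inflectional tangents, meet $X$ in fewer than five points. We take $n$ on none of them. The projection of $X$ from $n$ is then a connected covering of degree six with simple branching. Its monodromy group is transitive and generated by transpositions, so it is the symmetric group $\mathfrak{S}_6$. In particular the plate is not symmetric.

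Lemma \ref{LemReal} gives one regular triple, and analytic continuation then gives (H1). The relations $\sum c_jp_j\equiv0$ with $\sum c_j=0$ form a proper invariant subspace of an irreducible representation of $\mathfrak{S}_6$. They are therefore trivial, which is (H2).

For (H3), consider a tangent line through $n$. It carries one double and four simple eigenvalues. We show that for generic $n$, three of the simple ones form a suitable triple.

\emph{The sums.} Fix the line, with an affine coordinate in which its five points on $X$ are $s_0,\dots,s_4$ and $n$ is $s$. Up to an affine map, the eigenvalues are the numbers $1/(s_j-s)$. An equality between the sums of two triples with different values is a non-trivial relation $\sum c_j/(s_j-s)=0$. It holds for finitely many $s$ only. The tangent lines form an algebraic family of dimension one, so the points $n$ at which such an equality occurs lie on an algebraic curve. We exclude this curve.

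\emph{The tractions.} Since $X$ is smooth, the adjugate of $\Gamma(\zeta)$ does not vanish on $X$. So $\ker\Gamma(\zeta)$ is a line $\Cplx a(\zeta)$, and the adjugate is proportional to $a\odot a$. The stress $\sigma(\zeta):=C(a\odot\zeta)$ is a non-zero symmetric matrix with $\sigma\zeta=0$.

Let $\zeta=\theta+pn$ be the point of tangency. Suppose that the four simple tractions do not span $\Cplx^3$, and take $v\ne0$ orthogonal to them. Then $\sj v$ is orthogonal to the four eigenvectors for $[\cdot,\cdot]$, so it lies in the generalized eigenspace of $p$. Hence either $\sj v$ or $(N-p)\sj v$ is an eigenvector for $p$. By (\ref{Eigenvectors}), $\sigma n$ is zero in the first case, and proportional to $(\sQ-\sR\sT^{-1}\sR^\top)v$ in the second.

The symmetries of $C$ give $\sQ n=\sR\theta$ and $\sR^\top n=\sT\theta$. So the symmetric matrix $\sQ-\sR\sT^{-1}\sR^\top$ annihilates $n$, and in both cases $n\cdot\sigma n=0$. Together with $\sigma\zeta=0$, this says that the quadratic form $\sigma(\zeta)$ vanishes on the tangent line. Equivalently,
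\begin{equation}\label{Factor}
\sigma(\zeta)=\nu(\zeta)\odot\tau\quad\mbox{for some }\tau\in\Cplx^3,\qquad\mbox{where }\nu:=\nabla\det\Gamma.
\end{equation}

This algebraic condition holds either at finitely many points of $X$ or at all of them. To exclude the second case we compare degrees of maps from $X$ to projective spaces. Polynomials of degree $k$ without common zero on $X$ define a map of degree $6k$, and degrees add under $\odot$. So $\zeta$, $\nu$ and $a\odot a$ have degrees $6$, $30$ and $24$. Hence $a$ has degree $12$ and $\sigma$ has degree $18$. If (\ref{Factor}) held everywhere, $\sigma$ would have degree at least $30$.

Thus (\ref{Factor}) holds for finitely many tangent lines, and we take $n$ on none of them. Three of the four simple tractions are then independent, which proves (H3).
\end{proof}

\begin{proposition}\label{PropCubic}
For a cubic crystal with Voigt constants $c_{11},c_{12},c_{44}$, set $k:=c_{11}-c_{12}-2c_{44}$ and $b:=c_{12}+c_{44}$. The sextic $X$ is smooth if
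\begin{equation}\label{CubicCond}
k\,b\,\big(k(k+3b)+c_{44}(3k+8b)\big)\ne0.
\end{equation}
\end{proposition}
\begin{proof}
Let $e_1,e_2,e_3$ be the elementary symmetric functions of the $y_j:=\zeta_j^2$. We have $\Gamma=\operatorname{diag}(c_{44}e_1+ky_j)+b\,\zeta\zeta^\top$, so that $\det\Gamma=P(y):=A_1e_1^3+A_2e_1e_2+A_3e_3$, with
\[
A_1=c_{11}c_{44}^2,\qquad A_2=c_{44}k(k+2b),\qquad A_3=k^2(k+3b).
\]
These coefficients are non-zero, since $k+2b$ and $k+3b$ are positive for a positive definite tensor. A singular point with $\zeta_3=0$ would give a double root of $P(y_1,y_2,0)$. This requires $A_2(4A_1+A_2)=0$, whereas $2(4A_1+A_2)=P(1,1,0)>0$.

At a singular point, all $y_j$ are therefore non-zero and $\nabla P=0$. As $P(1,1,1)>0$, we may assume that $y_1\ne y_2$. From $\partial_1P-\partial_2P=(y_2-y_1)(A_2e_1+A_3y_3)$ we get $y_3=-A_2e_1/A_3$, and in particular $e_1\ne0$. Then $P=0$ becomes $A_1A_3^2-A_2^2A_3-A_2^3=0$. The left-hand side equals $-c_{44}^2k^3b^2\big(k(k+3b)+c_{44}(3k+8b)\big)$, which contradicts (\ref{CubicCond}).
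\end{proof}

Silicon, for which $(c_{11},c_{12},c_{44})\approx(166,64,80)$ GPa, satisfies (\ref{CubicCond}). Smoothness is the non-vanishing of a discriminant. So it also holds for generic triclinic, monoclinic, orthotropic, trigonal and tetragonal materials, since each of these classes contains the cubic one.

\subsection{Plates cut along a plane of symmetry}

Theorem \ref{ThmCuts} does not cover symmetric plates, which are the most common in practice. We treat them now, with $n=(0,0,1)$ again.

\begin{theorem}\label{ThmClasses}
Consider any of the following linear spaces of tensors: all tensors; those invariant under $z\mapsto-z$; the orthotropic tensors, or the cubic tensors, with the coordinate axes as axes of symmetry; the tensors which are transversely isotropic about the $x_1$-axis. In each space, every positive definite tensor outside a proper algebraic subset defines an admissible plate.
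\end{theorem}
\begin{proof}
Conditions (H1)--(H3) make sense for complex tensors with $\det\sT\ne0$. Condition (H2) is the non-vanishing of a Wronskian, which is rational in $C$, $t$ and the eigenvalues. By Chevalley's theorem, the conditions therefore define a constructible set in each complexified space.

This set is open. For (H1) and (H2) this is clear. For (H3), a triple with the required properties persists under small changes of $(C,\theta)$, and the projective line is compact. A non-empty open constructible set contains the complement of a proper algebraic subset. So it suffices to give one example in each space. Theorem \ref{ThmCuts} and Proposition \ref{PropCubic} do this for the space of all tensors. The two examples below cover the other spaces. We write $y_j:=\theta_j^2$.

\emph{A cubic plate.} Take $(c_{11},c_{12},c_{44})=(3,-1,1)$. Then $\Gamma$ is diagonal, and (\ref{Eigenvectors}) gives
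\[
\begin{array}{lll}
q_1^2=-3y_1-y_2,&q_2^2=-y_1-3y_2,&q_3^2=-(y_1+y_2)/3,\\[3pt]
b_1=(q_1,0,-\theta_1),\qquad&b_2=(0,q_2,-\theta_2),\qquad&b_3=(\theta_1,\theta_2,3q_3).
\end{array}
\]
The minors $\det(b_j',b_k')$ for $(j,k)=(1,2),(1,3),(2,3)$ are $q_1q_2$, $q_1\theta_2$ and $-q_2\theta_1$. A loop around a zero of $q_j^2$ changes the sign of $q_j$ alone. This gives (H2) and, with Lemma \ref{LemReal}, the generic regularity of the triples $\{\pm q_1,\pm q_2,\pm q_3\}$. The other triples are generically regular by (\ref{MixedDet}), so (H1) holds.

Up to the exchange of the indices $1$ and $2$, multiple eigenvalues occur in four cases.
\[
\begin{array}{c|c|c|c}
(y_1,y_2)&(q_1^2,q_2^2,q_3^2)&K&\mbox{determinant of the tractions, up to sign}\\\hline
(1,-3)&(0,8,2/3)&\{q_2,-q_2,q_3\}&2q_2\theta_1\theta_2\\
(1,-1)&(-2,2,0)&\{q_1,-q_1,q_2\}&2q_1q_2\theta_1\\
(1,1)&(-4,-4,-2/3)&\{2i,2i,i\sqrt{2/3}\}&4i(\sqrt6-1)\\
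(1,-4)&(1,11,1)&\{1,\sqrt{11},1\}&4(\sqrt{11}-1)
\end{array}
\]
In each case $K$ is regular. The ratio of the two distinct non-zero values of $q_j^2$ is never the square of a rational number, so only $K$ and $-K^c$ have the sum $P_K$. This proves (H3).

\emph{A plate with fibres along $x_1$.} Take $c_{11}=2$, $c_{22}=c_{33}=3$, $c_{12}=c_{13}=-1$ and $c_{23}=c_{44}=c_{55}=c_{66}=1$. The polarizations are $(1,0,0)$, $(0,\theta_2,q_2)$ and $(0,-q_3,\theta_2)$. With $s:=y_1+2y_2$, we find
\[
\begin{array}{lll}
q_1^2=-2y_1-y_2,&q_2^2=-y_1/3-y_2,&q_3^2=-y_1-y_2,\\[3pt]
b_1=(q_1,0,-\theta_1),\qquad&b_2=(\theta_1q_2,2\theta_2q_2,-s),\qquad&b_3=(\theta_1\theta_2,s,2\theta_2q_3).
\end{array}
\]
The three minors are $2q_1q_2\theta_2$, $q_1s$ and $q_2\theta_1^3$. Conditions (H1) and (H2) follow as before.

Two of the $q_j^2$ coincide only in the direction $\theta=(0,1)$. There the triple $\{i,i,i\}$ satisfies (H3) by Lemma \ref{LemReal}. Where $q_j=0$, we have $\theta_1\theta_2s\ne0$, so $\{q_k,-q_k,q_l\}$ is regular by (\ref{MixedDet}). For $j=1,2,3$, the ratio of the other two squares is $5/3$, $5/2$ and $-3/2$ respectively. None is the square of a rational number, so (H3) holds.
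\end{proof}

\subsection{Plates with rotational symmetry}

Some anisotropy in the plane of the plate is necessary. The classical torsional modes (compare \cite{Chorfi}) show that without it Theorem \ref{ThmNoTrap} fails at every frequency.

\begin{proposition}
Assume that $C$ is isotropic, or transversely isotropic about $n$. For every $\om>0$, some constant density in the cylinder $\{|x|<1\}\times I$ produces a trapped mode.
\end{proposition}
\begin{proof}
Take $q\in\frac{\pi}{2h}\mathbb{N}$ and $\gamma>0$ with $c_{66}\gamma^2=c_{44}q^2-\om^2$. In polar coordinates $(\varrho,\varphi)$, the field $u=v(\varrho)\cos(q(z+h))\,e_\varphi$ has no traction on the faces. It solves the equation if
\[
-c_{66}(v''+v'/\varrho-v/\varrho^2)+c_{44}q^2v=\om^2\rho\,v.
\]
Between two zeros of the Bessel function $J_1$, choose $k$ with $kJ_1'(k)/J_1(k)=\gamma K_1'(\gamma)/K_1(\gamma)$, where $K_1$ is the Macdonald function. Set $v=K_1(\gamma\varrho)/K_1(\gamma)$ for $\varrho>1$. For $\varrho<1$, set $v=J_1(k\varrho)/J_1(k)$ and $\rho=(c_{66}k^2+c_{44}q^2)/\om^2$.
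\end{proof}

\section{Concluding remarks}

We have shown that in a generic anisotropic plate, the assumption that trapped modes are absent can be dropped, for all defects and all frequencies. Several questions remain. Our conditions are sufficient, and we have not classified the exceptional tensors and cuts. Laminated and piezoelectric plates have dispersion relations similar to (\ref{Expansion}), and the method should apply once the analogues of (P1)--(P3) and (H3) are checked. It would also be useful to bound from below the radiation loss of the resonances which replace trapped modes when the anisotropy is weak. Finally, the argument needs two unbounded directions. In the strip of \cite{BCF} the modal exponents form a discrete set, and no analytic continuation links the evanescent modes to the propagating ones.

\section*{Appendix}

We list the standard facts used above. For (A1)--(A3) see \cite[Chapter 1]{Chirka}, for (A4) see \cite[Chapter 3]{Ransford}, and for (A5) see \cite{Malgrange}.
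\begin{itemize}
\item[(A1)] An irreducible analytic curve in a domain of $\Cplx^2$ is not compact, and its regular part stays connected when a discrete set is removed. A holomorphic function which vanishes on an arc of the curve vanishes on the whole curve. A holomorphic function which vanishes on $Z(f)$, with $f$ reduced, is divisible by $f$.
\item[(A2)] A closed analytic curve of $\Cplx^2$ on which $|z_1|\le c(1+|z_2|)$, in some linear coordinates, is algebraic.
\item[(A3)] If a holomorphic map into $\Cplx^k$ has rank less than $k$ on each stratum of an analytic set, the image of this set lies in a countable union of complex submanifolds of dimension less than $k$. Such a union meets $\R^k$ in a set of measure zero.
\item[(A4)] A bounded superharmonic function on the complement of a closed countable subset of $\Cplx$ is constant.
\item[(A5)] Let $f_1$, $f_2\not\equiv0$ and $f_1/f_2$ be entire, with $|f_1|,|f_2|\le c\,e^{c|\xi|}$. Then $|f_1/f_2|\le c'e^{c'|\xi|}$, where $c'$ depends only on $c$ and $f_2$. The same therefore holds when $f_1$ takes its values in a Hilbert space.
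\end{itemize}

\end{document}
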